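\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\emparagraph}[1]{\medskip\noindent\emph{#1}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\RoundRobin}{\textsc{RoundRobin}}
\newcommand{\Simple}{\textsc{SimpleGossip}}
\newcommand{\Fast}{\textsc{FastGossip}}
\newcommand{\Cleanup}{\textsc{Cleanup}}

\begin{document}

\title{Randomized Gossiping in Ad-Hoc Radio Networks\\ in $O(n(\log\log n)^2)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider gossiping in ad-hoc radio networks. Each of the $n$ nodes of an unknown, strongly connected directed graph holds a \emph{rumor}, and every rumor must reach every node. Simultaneous transmissions collide, and collisions cannot be detected.

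We give a randomized protocol that completes gossiping on every such network in expected time $O(n(\log\log n)^2)$. This improves the $O(n\log^2 n)$ bound obtained by Czumaj and Rytter in 2003, and it is within a factor $O((\log\log n)^2)$ of optimal. Since deterministic protocols need $\Omega(n\log n)$ steps, it also shows that randomization speeds up gossiping.
\end{abstract}

\section{Introduction}

In the \emph{gossiping} problem, every node of a radio network starts with a private message, called its \emph{rumor}, and all nodes must learn all rumors. The network is a strongly connected directed graph. A transmission is heard by the out-neighbors of the sender, except that a node with two or more transmitting in-neighbors hears nothing and cannot tell this from silence. In the \emph{ad-hoc} setting, the nodes know their number $n$ and their own labels $0,1,\dots,n-1$, but nothing about the edges. One message may contain any number of rumors.

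Gossiping needs $n-1$ steps even on a star, since the center hears one leaf at a time. With randomization, a single rumor can be broadcast in $O(n)$ steps on any network. The question we address is how much more it costs to disseminate all $n$ rumors.

\paragraph{Our results.}
We show that the extra cost is at most a factor $O((\log\log n)^2)$. Our protocol always completes gossiping, and its expected running time on every network is $O(n(\log\log n)^2)$. To our knowledge, the best previously published bound is $O(n\log^2 n)$~\cite{CR}. The new bound lies below the $\Omega(n\log n)$ lower bound for deterministic protocols, so it separates the randomized and deterministic complexities of gossiping.

The earlier randomized protocols double the number of copies of each rumor about $\log n$ times, and they spend $\Omega(n)$ steps on each doubling. We keep the doublings, but make most of them cost $o(n)$ on average by running many broadcasts at once. The obstacle is that some of these broadcasts may interfere with almost all the others. We detect the offending broadcasts with a small random sample of paths, and cancel them in advance for all doublings simultaneously. After that, each node can cause substantial interference in only $O(\log\log n)$ doublings.

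Our bound holds in expectation. Restarting the protocol $O(\log n)$ times gives time $O(n\log n(\log\log n)^2)$ with high probability. We do not determine whether linear time is possible on all networks, and we make no progress on deterministic gossiping.

\paragraph{Related work.}
Randomized broadcasting goes back to Bar-Yehuda, Goldreich and Itai~\cite{BGI}. For networks of diameter $D$ it can be done in optimal time $O(D\log(n/D)+\log^2 n)$~\cite{CR,KP}. For gossiping, Chrobak, G\k{a}sieniec and Rytter~\cite{CGR04} achieved expected time $O(n\log^4 n)$. This was improved to $O(n\log^3 n)$ by Liu and Prabhakaran~\cite{LP}, and to $O(n\log^2 n)$, with high probability, by Czumaj and Rytter~\cite{CR}.

For deterministic gossiping, the best published bound is $O(n^{4/3}\,\mathrm{polylog}\,n)$~\cite{GRX}, and Wu and Chrobak~\cite{WC} recently gave faster protocols for sparse graphs. The $\Omega(n\log n)$ lower bound comes from broadcasting~\cite{BDP,CMS}; see also~\cite{CC,CCG}. If a message may contain only one rumor, then gossiping requires $\Omega(n^2)$ steps~\cite{GP}.

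Several of our tools come from this literature. Doubling by limited broadcasts from random nodes is the method of~\cite{CGR04}. Our broadcasting primitive and its analysis along a path are variants of those in~\cite{BGI,CR,KP}. Using strong connectivity to tell the nodes which rumors have been collected is an idea from~\cite{CGR02}. It was observed in~\cite{GRX} that a rumor only needs to reach a node whose own rumor has been collected. The symmetry argument in Lemma~\ref{lem:routes} is standard in random sampling; see~\cite{GW}. The new part is the method of sharing time among broadcasts in Section~\ref{sec:fast}.

\paragraph{Connections to other problems.}
In \emph{information gathering}, all rumors must be delivered to one target node. Chrobak and Costello~\cite{CC} solved this problem on trees in time $O(n\log\log n)$, deterministically and with one rumor per message. They proposed trees as a step toward the complexity of gossiping in arbitrary graphs. Our protocol works by gathering the rumors in one node, so it gives a comparable bound for all strongly connected graphs, using randomization and large messages. It does not apply to graphs that are not strongly connected, because it needs a constant number of messages from the target to the other nodes. The slower protocols of~\cite{CGR04,LP} need no such feedback~\cite{CCG}.

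\section{Preliminaries}\label{sec:prelim}

This section defines the model and the primitives used by our protocols.

\paragraph{Radio networks.}
A network is a strongly connected directed graph on $V=\{0,1,\dots,n-1\}$. We call node $0$ the \emph{leader}. By $\dist(u,v)$ we denote the length of a shortest path from $u$ to $v$. For a set or a path $A$, we let $\dist(u,A)=\min_{v\in A}\dist(u,v)$, which is $\infty$ if $A$ is empty. For a simple path $P=(v_0,\dots,v_\ell)$ with $\ell\ge1$, let $N(P)$ be the set of nodes that have an out-neighbor among $v_1,\dots,v_\ell$. In particular, $v_0,\dots,v_{\ell-1}\in N(P)$.

Logarithms are to base $2$, and $n$ is assumed to be sufficiently large. Let $J=\lceil\log n\rceil$, let $m$ be the smallest power of $2$ with $m\ge J$, and put
\[
\mu=\log m=\Theta(\log\log n),\qquad \lambda=7m^2,\qquad \kappa=384 .
\]
A probability is \emph{negligible} if it is $e^{-\Omega(m^2)}$. A union of polynomially many events of negligible probability has negligible probability.

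We use two Chernoff bounds. A binomial variable with mean at most $\nu$ exceeds $2\nu$ with probability at most $e^{-\nu/3}$. If $Y_1,\dots,Y_b\in[0,M]$, and each $Y_t$ has conditional expectation at least $p$ given the past, then
\begin{equation}\label{eq:chernoff}
\Pr\Big[\sum_t Y_t\le pb/2\Big]\le e^{-pb/(8M)} .
\end{equation}

\paragraph{Gossiping protocols.}
All nodes start at step $0$ and have private random coins. In each step a node either transmits or listens. A listening node receives a message if and only if exactly one of its in-neighbors transmits. The running time is the number of steps until all nodes have all rumors. For example, the protocol \RoundRobin, in which the nodes transmit one at a time in cyclic order, has running time at most $n^2$.

Every message will contain all that its sender knows, including a log of all receptions it has learned about. Thus, if a chain of receptions at increasing times leads from $u$ to $v$, then $v$ knows this chain and the rumors of all nodes on it.

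\paragraph{Waves.}
A \emph{wave} of \emph{length} $b$ from a \emph{source} $z$ is a broadcast limited to $b$ \emph{rounds}. The source draws independent exponents $k_1,\dots,k_b$, with
\[
\Pr[k_t=i]=\frac1{(i+1)(i+2)}\qquad (i=0,1,2,\dots),
\]
and these are included in the messages of the wave. A node is \emph{informed} by the wave if it is the source or has received one of these messages. In round $t$, each node informed before this round transmits with probability $2^{-k_t}$, independently of the others. After $t$ rounds, all informed nodes are within distance $t$ from $z$.

A list of waves can be executed in two ways.
\begin{itemize}
\item In a \emph{private} execution the waves run one after another, one round per step.
\item In a \emph{shared} execution with $\sigma$ \emph{slots}, all waves have the same length $b$, and time is divided into $b$ frames of $\sigma$ steps. Each wave performs its round $t$ in a uniformly random step of frame $t$. These choices are independent, are made by the sources, and are included in the messages. A node that should transmit for several waves in one step does so only for the first of them on the list.
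\end{itemize}
In both cases, which receptions occur does not depend on the rumors or logs being sent. We say that a wave of length $b$ from $z$ \emph{threatens} a node $v$ if $\dist(z,v)\le b$.

\begin{lemma}\label{lem:round}
Suppose that at the start of a round of some wave, an uninformed node $v$ has $a\ge1$ informed in-neighbors, and condition on all earlier rounds. In a private execution, $v$ becomes informed in this round with probability at least $1/\min(24a,\lambda)$. In a shared execution in which at most $\sigma/2$ waves threaten $v$, half of this bound holds.
\end{lemma}

\begin{proof}
Let $i=\lceil\log a\rceil$. If the exponent of the round is $i$, then exactly one of the $a$ nodes transmits with probability $a2^{-i}(1-2^{-i})^{a-1}\ge 1/(2e)>1/6$. The first claim follows, since $(i+1)(i+2)\le4a$ and $6(i+1)(i+2)\le\lambda$.

In a shared execution, only a wave that threatens $v$ can make $v$ or an in-neighbor of $v$ transmit. With probability at least $1/2$, no other such wave chooses the same step of the frame as our wave. This event is independent of the exponent and the coins of our wave in this round.
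\end{proof}

\begin{lemma}\label{lem:wave}
\emph{(a)} Let $P=(v_0,\dots,v_\ell)$ be a simple path with $\ell\ge1$, let $z\in N(P)$, and let $s\ge1$ be an integer. Consider a wave of length $\kappa s$ from $z$, executed either privately or in a shared execution in which each node of $P$ is threatened by at most $\sigma/2$ waves. Except with probability $\exp(-\max(1,s/\lambda))$, the wave informs $v_\ell$ or at least $s$ nodes of $N(P)$.

\emph{(b)} If $\dist(z,v)\le d$ and $d\ge m^2$, then a private wave from $z$ informs $v$ within $2\lambda d$ rounds, except with negligible probability.
\end{lemma}

\begin{proof}
(a) Define the \emph{index} of $w\in N(P)$ as the largest $i$ such that $(w,v_i)$ is an edge. Consider a round $t$ before which the stated goal has not been reached. Let $i$ be the largest index of an informed node, and let $a$ be the number of informed nodes of index $i$, so that $1\le a<s$. The node $v_i$ is uninformed: for $i=\ell$ this is our assumption, and for $i<\ell$ it holds because $v_i$ has index greater than $i$. Every in-neighbor of $v_i$ has index at least $i$, so $v_i$ has exactly $a$ informed in-neighbors.

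Let $Y_t=\min(a,\lambda)$ if $v_i$ becomes informed in round $t$, and $Y_t=0$ otherwise. In rounds after the goal is reached, let $Y_t=1$. Then $Y_t\le M=\min(s,\lambda)$, and by Lemma~\ref{lem:round} the conditional expectation of $Y_t$ is at least $1/48$.

Suppose that the goal is never reached. After each round with $Y_t>0$ the largest index increases, so different such rounds count disjoint sets of informed nodes of $N(P)$. Hence $\sum_tY_t<s$. By~\eqref{eq:chernoff}, with $p=1/48$ and $b=384s$, this has probability at most $e^{-s/M}$.

(b) Assume $z\ne v$, and let $P$ be a shortest path from $z$ to $v$. While $v$ is uninformed, define $i$ as above, and let $Y_t$ indicate that $v_i$ becomes informed in round $t$. Afterwards let $Y_t=1$. The conditional expectation of $Y_t$ is at least $1/\lambda$. If $v$ is uninformed after $2\lambda d$ rounds then $\sum_tY_t<d$, which by~\eqref{eq:chernoff} has probability at most $e^{-d/4}$.
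\end{proof}

\paragraph{Announcements and polls.}
An \emph{announcement} is a private wave of length $\kappa(n+1)$ from the leader. By Lemma~\ref{lem:wave}(a), with $s=n+1$, it informs all nodes except with negligible probability. The leader uses announcements to distribute the schedule of the steps that follow, including the starting time of the next announcement. To simplify the presentation, we assume that announcements always succeed and convey only the leader's message. The first assumption is removed at the end of Section~\ref{sec:fast}.

Call a node \emph{known} if the leader has its rumor. From the logs, the leader can construct a tree that spans the known nodes and is directed toward the leader. In a \emph{poll}, the leader announces such a tree, and then the known nodes transmit one at a time, in order of non-increasing depth. A poll takes $O(n)$ steps. It delivers to the leader all the information that the known nodes had when it began.

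\section{An $O(n\log n\log\log n)$-Time Protocol}\label{sec:simple}

We start with a protocol \Simple, a version of the doubling method of~\cite{CGR04}. Its components will be reused in the next section.

\emparagraph{Levels.}
Fix a nonempty \emph{pool} $X\subseteq V$ and a parameter $\gamma\ge1$. For $j=0,1,\dots,\lceil\log|X|\rceil$, \emph{level $j$} consists of $\lceil\gamma|X|/2^j\rceil$ waves, each of length
\[
b_j=\kappa\,2^{j+1}.
\]
Their sources are independent uniform samples from $X$, drawn and announced by the leader. A node that is sampled several times starts several independent waves. Executed privately, one level takes $O(\gamma|X|)$ steps.

The levels are executed in increasing order. To analyze them, fix a node $x\ne0$ and a simple path $P$ from $x$ to the leader. Initially, $x$ is the only \emph{carrier}. A node becomes a carrier when it is informed by a wave whose source was a carrier at the start of that wave's level. Every carrier has the rumor of $x$. The set of carriers at the start of level $j$ is determined by the lower levels. We consider the following invariant.

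\begin{description}
\item{$(\mathbf I_j)$} At the start of level $j$, the carriers include the leader, or a node outside $X$, or at least $2^j$ nodes of $N(P)$.
\end{description}

Since $x\in N(P)$, invariant $(\mathbf I_0)$ holds. After the last level, the third alternative requires more than $|X|$ carriers. So if the invariant holds then, the rumor has reached the leader or has left $X$.

\begin{lemma}\label{lem:level}
Condition on any outcome of the levels below $j$ for which $(\mathbf I_j)$ holds. If level $j$ is executed privately, then $(\mathbf I_{j+1})$ holds with probability at least $1-e^{-\gamma/2}$.
\end{lemma}

\begin{proof}
The first two alternatives persist. If neither holds, choose a set $A\subseteq N(P)\cap X$ of $2^j$ carriers. Call a wave of level $j$ successful if its source is in $A$ and it informs the leader or at least $2^{j+1}$ nodes of $N(P)$. By Lemma~\ref{lem:wave}(a), each wave is successful with probability at least $2^j/(2|X|)$, independently of the others. There are at least $\gamma|X|/2^j$ waves, so the probability that none is successful is at most $e^{-\gamma/2}$.
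\end{proof}

\emparagraph{Collecting the last rumors.}
The following procedure, which we call \Cleanup, completes gossiping. Let $X$ be the set of nodes that are not yet known. If $X\ne\emptyset$, execute all levels privately, with pool $X$ and $\gamma=6m$. Then perform a poll, and finally announce all rumors.

\begin{lemma}\label{lem:cleanup}
\Cleanup{} takes $O(n+|X|m^2)$ steps, and it completes gossiping with probability at least $1-n^{-2}$.
\end{lemma}

\begin{proof}
There are at most $J+1$ levels, each taking $O(m|X|)$ steps. By Lemma~\ref{lem:level}, the rumor of a given $x\in X$ fails to leave $X$ with probability at most $(J+1)e^{-3m}\le(J+1)n^{-4}$. All nodes outside $X$ are known, so the poll collects every rumor that leaves $X$.
\end{proof}

Protocol \Simple{} executes levels $0,\dots,J$ privately, with pool $V$ and $\gamma=6\mu$, and then runs \Cleanup. Since $e^{-3\mu}\le m^{-4}$, the levels deliver each rumor to the leader with probability $1-O(m^{-3})$. So \Cleanup{} takes expected time $O(n)$, and the total is $O(n\log n\log\log n)$. Almost all of this time is spent on the $J+1$ levels, and we now show how to make them cheaper.

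\section{A Protocol with Running Time $O(n(\log\log n)^2)$}\label{sec:fast}

This section proves our main result.

\begin{theorem}\label{thm:main}
There is a randomized protocol that completes gossiping on every strongly connected $n$-node ad-hoc radio network in expected time $O(n(\log\log n)^2)$.
\end{theorem}

The protocol is called \Fast. It executes most levels in shared mode. By Lemma~\ref{lem:wave}(a), a rumor makes progress as long as one of its paths to the leader is threatened by few waves; collisions elsewhere do not matter. A wave that threatens the paths of many rumors is likely to threaten the path of a randomly chosen rumor. The leader therefore learns the paths of a few random rumors, and we classify the sources by their distance to these paths. Distant sources are harmless. Very close sources can be found and cancelled cheaply. Only the sources at intermediate distance have to be paid for, and each node is at intermediate distance for only $O(\mu)$ levels.

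Throughout Epochs 1--3 below, the pool is $V$ and $\gamma=6\mu$. Level $j$ thus has $q_j=\lceil\gamma n/2^j\rceil$ samples, and $q_jb_j=O(\mu n)$. Let
\[
j_0=6\mu,\qquad j_1=J-6\mu .
\]
Level $j$ is \emph{low} if $j<j_0$, \emph{middle} if $j_0\le j<j_1$, and \emph{high} if $j\ge j_1$. There are $O(\mu)$ low and high levels, and at most $m$ middle levels. For a middle level $j$ we put $d_j=b_j/m^4$. The definitions give
\begin{equation}\label{eq:params}
2^j\ge m^6,\qquad d_j\ge m^2,\qquad q_j\ge m^6/2,\qquad b_j\le b_{j_1}=O(n/m^6).
\end{equation}

The protocol has four epochs. Each of the first three begins with an announcement of its schedule.

\emparagraph{Epoch 1: sampling routes.}
The leader chooses $K=m^4$ independent uniform nodes, called \emph{probes}. Each probe starts a private wave of length $\kappa2^{j_1}$. Then the high levels are executed privately.

A \emph{relay} of a probe is a chain of receptions at increasing times that leads from the probe to the leader and uses only the probe's own wave and the waves of the high levels. The \emph{route} of the probe is the lexicographically first among the shortest node sequences of its relays. It is a simple path, because a loop can be cut out of a relay. If there is no relay, the route is empty. If the probe is the leader, its route is the single node $0$.

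The leader sees all relays in its log, so it can compute the routes $P_1,\dots,P_K$ of the probes. Let $Q$ consist of the leader and all nodes on these routes. All nodes of $Q$ are known. For each node $z$ we put
\[
r(z)=\dist(z,Q).
\]

For the analysis only, imagine one additional probe. It is a uniformly random node $x$, with its own independent wave, and it uses the same execution of the high levels. Let $P$ be its route. The pair $(x,P)$ has no effect on the protocol.

\begin{lemma}\label{lem:routes}
With probability $1-O(m^{-2})$, the route $P$ is nonempty and, for every middle level $j$, the set
\[
F_j=\{z:\ \dist(z,P)\le b_j<r(z)\}
\]
has at most $n/m$ elements.
\end{lemma}

\begin{proof}
Suppose $x\ne0$, and fix a shortest path from $x$ to the leader. Regard the nodes informed by the wave of $x$ as the initial carriers. By Lemma~\ref{lem:wave}(a), invariant $(\mathbf I_{j_1})$ holds for this path, except with negligible probability. By Lemma~\ref{lem:level}, the high levels then make the leader a carrier with probability $1-O(m^{-3})$. In that case a relay exists.

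Now condition on the samples and coins of the high levels. A route is then determined by its probe and the coins of the probe's wave, so $P,P_1,\dots,P_K$ are independent and identically distributed. If $z\in F_j$, then $P$ is the only one of these $K+1$ routes within distance $b_j$ from $z$. By symmetry, this has probability at most $1/(K+1)$. Hence the expectation of $|F_j|$ is at most $n/m^4$, and Markov's inequality gives $\Pr[\,|F_j|>n/m\,]\le m^{-3}$. A union bound over the middle levels completes the proof.
\end{proof}

\emparagraph{Epoch 2: cancelling sources and allocating slots.}
For each middle level $j$, the leader now draws the $q_j$ samples that will be used in Epoch~3. It also draws $m^3$ further independent uniform nodes, called \emph{tests}. The following waves are executed privately:
\begin{itemize}
\item from each sample of each middle level $j$, a \emph{short wave} of length $2\lambda d_j$;
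\item from each test, a wave of length $2\lambda b_{j_1}$.
\end{itemize}
The epoch ends with a poll, which tells the leader which of these waves informed which nodes of $Q$, and in which rounds.

A sample is \emph{cancelled} if its short wave informed a node of $Q$. The node of a cancelled sample is known from now on. For a test, let $\tau$ be the number of rounds its wave needed to inform a node of $Q$, with $\tau=\infty$ if it informed none. For each middle level $j$, let $c_j$ be the fraction of tests with $d_j<\tau\le2\lambda b_j$, and set
\[
\sigma_j=\lceil 8q_j(c_j+1/m)\rceil .
\]
The purpose of $c_j$ is to estimate from above the size of the set
\[
M_j=\{z:\ d_j<r(z)\le b_j\}.
\]

\begin{lemma}\label{lem:tests}
We always have $\sum_jc_j=O(\mu)$. For any outcome of Epoch~1, except with negligible probability, $|M_j|\le n(2c_j+1/m)$ for all middle levels $j$.
\end{lemma}

\begin{proof}
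A test counts toward $c_j$ only if $\tau/(2\lambda)\le b_j<m^4\tau$. The endpoints of this interval differ by a factor $14m^6$, and $b_j$ doubles with $j$. So each test counts for at most $6\mu+5$ levels, which proves the first claim.

Consider a test at a node $z\in M_j$. It has $\tau\ge r(z)>d_j$, and by Lemma~\ref{lem:wave}(b) it has $\tau\le2\lambda b_j$, except with negligible probability. So we may assume that every test in $M_j$ counts toward $c_j$. If $|M_j|\le n/m$, there is nothing to prove. Otherwise the expected number of tests in $M_j$ is at least $m^2$. By~\eqref{eq:chernoff}, their fraction among all tests is at least $|M_j|/(2n)$, except with negligible probability.
\end{proof}

\emparagraph{Epoch 3: gathering.}
Levels $0,1,\dots,J$ are executed in order. The low and high levels use fresh samples and are executed privately. A middle level $j$ uses those of its samples from Epoch~2 that were not cancelled. Their waves have length $b_j$, use fresh coins, and are executed in shared mode with $\sigma_j$ slots. The epoch ends with a poll.

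\begin{lemma}\label{lem:gather}
The expected number of nodes that are not known after Epoch~3 is $O(n/m^2)$.
\end{lemma}

\begin{proof}
Since $x$ is uniform and independent of the execution, it suffices to show that $x$ is known after Epoch~3 with probability $1-O(m^{-2})$. Condition on Epoch~1, on $(x,P)$, and on the tests and their waves. At a cost of $O(m^{-2})$ in probability, we may assume that the conclusions of Lemmas~\ref{lem:routes} and~\ref{lem:tests} hold. We may also assume that $x\ne0$.

This conditioning fixes $Q$ and all the numbers $\sigma_j$. The remaining randomness that matters splits into independent parts, one for each level. The part of level $j$ consists of its samples, their short waves if $j$ is a middle level, and the coins used by this level in Epoch~3.

Define carriers as in Section~\ref{sec:simple}, using only the waves of Epoch~3. We prove that the following invariant is maintained.

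\begin{description}
\item{$(\mathbf I'_j)$} At the start of level $j$, the carriers include the leader, or the node of a cancelled sample from a level below $j$, or at least $2^j$ nodes of $N(P)$.
\end{description}

Invariant $(\mathbf I'_0)$ holds, and whether $(\mathbf I'_j)$ holds is determined by the levels below $j$. Condition on an outcome of these levels for which it holds. We claim that $(\mathbf I'_{j+1})$ then fails with probability $O(m^{-4})$. The first two alternatives persist, so assume that there is a set $A\subseteq N(P)$ of $2^j$ carriers. If $j$ is low or high, the claim follows from Lemma~\ref{lem:level}.

Let $j$ be a middle level. We first bound the number of its waves that threaten $P$. Put $\nu=2q_j(c_j+1/m)$. By our assumptions,
\[
|M_j\cup F_j|\le 2n(c_j+1/m),
\]
so the expected number of samples in $M_j\cup F_j$ is at most $\nu$. By~\eqref{eq:params} we have $\nu\ge m^5$. Hence, except with negligible probability, at most $2\nu\le\sigma_j/2$ samples lie in $M_j\cup F_j$. Also, by Lemma~\ref{lem:wave}(b), every sample $z$ with $r(z)\le d_j$ is cancelled, except with negligible probability.

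Suppose that both of these events occur, and let $z$ be a sample that is not cancelled and whose wave threatens a node of $P$. Then $r(z)>d_j$ and $\dist(z,P)\le b_j$. If $r(z)\le b_j$ then $z\in M_j$, and otherwise $z\in F_j$. So each node of $P$ is threatened by at most $\sigma_j/2$ waves.

Next, the probability that no sample lies in $A$ is at most $(1-2^j/n)^{q_j}\le e^{-\gamma}\le m^{-4}$. Condition on samples and short waves for which none of these three failures occurs, and consider the first sample $z\in A$. If it is cancelled, the second alternative of $(\mathbf I'_{j+1})$ holds. Otherwise we apply Lemma~\ref{lem:wave}(a) to its wave, with $s=2^{j+1}\ge m^6$. Except with negligible probability, this wave informs the leader or at least $2^{j+1}$ nodes of $N(P)$, and all nodes it informs become carriers. This proves the claim.

Summing over the levels, $(\mathbf I'_{J+1})$ holds with probability $1-O(m^{-3})$. Its third alternative is impossible, since $2^{J+1}>n$. So some carrier is a known node, and the poll delivers the rumor of $x$ to the leader.
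\end{proof}

\emparagraph{Epoch 4: the remaining rumors.}
The protocol runs \Cleanup.

\emparagraph{Running time.}
There are $O(1)$ announcements and polls, and they take $O(n)$ steps in total. The low and high levels of Epochs 1 and 3 take $O(\mu n)$ steps each, or $O(\mu^2n)$ in total. By~\eqref{eq:params}, the waves of the probes and tests take $O((m^4+m^3\lambda)\,n/m^6)=O(n)$ steps. The short waves take
\[
\sum_j 2\lambda d_jq_j=O\Big(m\cdot\frac{\lambda}{m^4}\cdot\mu n\Big)=O(n)
\]
steps, where the sum is over the middle levels. By Lemma~\ref{lem:tests}, the middle levels of Epoch~3 take
\[
\sum_j\sigma_jb_j\;\le\;\sum_j\Big(8q_jb_j\,(c_j+1/m)+b_j\Big)\;=\;O(\mu n)\Big(1+\sum_jc_j\Big)\;=\;O(\mu^2n)
\]
steps. Finally, by Lemmas~\ref{lem:cleanup} and~\ref{lem:gather}, Epoch~4 takes expected time $O(n)$. The expected length of the whole schedule is therefore $O(\mu^2n)$.

\paragraph{Removing simplifying assumptions.}
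We assumed that all announcements succeed. In the actual protocol, a node that misses an announcement stops taking part in the epochs. The actual execution agrees with the one analyzed above unless one of the $O(1)$ announcements fails, which has negligible probability. Together with Lemma~\ref{lem:cleanup}, this shows that the four epochs complete gossiping with probability $1-O(n^{-2})$.

To cover the remaining cases, we run the four epochs in the odd steps and an independent copy of \RoundRobin{} in the even steps. Gossiping is then always complete after $2n^2$ steps, and the expected running time is at most
\[
O(\mu^2n)+2n^2\cdot O(n^{-2})=O(n(\log\log n)^2).
\]
This completes the proof of Theorem~\ref{thm:main}.

\end{document}
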